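\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\BB}{\mathbb B}
\newcommand{\X}{\mathfrak X}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\divo}{\operatorname{div}_H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}{-\hskip-1.08em\int}
\newcommand{\dx}{\,dx}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\loc}{loc}
\allowdisplaybreaks

\begin{document}
\title[Gradient regularity in Carnot groups]{Gradient regularity for monotone equations in Carnot groups: a transference principle}
\author{Claude}
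\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for scalar quasi-linear equations, the geometry of a Carnot group creates no new singularities of the gradient. The equations are monotone with a polynomial modulus. They may be non-differentiable, and their growth is governed by an arbitrary anisotropic Young function with exponents $1<p\le q<\infty$. On every Carnot group, of any step, bounded solutions are locally Lipschitz continuous, with no restriction on the gap between $p$ and $q$. Moreover, every modulus of continuity valid for the gradient in the Euclidean case is inherited by the horizontal gradient, up to a power change of variable. When strict monotonicity is dropped, the horizontal gradient is still integrable to every power, and in the case of $p$-growth the local Calder\'on-Zygmund theory holds with VMO coefficients.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
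\tableofcontents

\section{Introduction}
This paper deals with equations of the form
\begin{equation}\label{eq}
\divo A(\X u)\ni 0,\qquad \X u=(X_1u,\dots,X_nu),
\end{equation}
in an open subset $\Omega$ of a Carnot group $\G$ with generators $X_1,\dots,X_n$. Here $A$ is an everywhere defined maximal monotone map of $\R^n$, for instance a continuous monotone vector field or the subdifferential of a convex function. Its growth is measured by an even convex function $\Phi\colon\R^n\to[0,\infty)$ such that
\begin{equation}\label{phi}
t^p\Phi(\xi)\le\Phi(t\xi)\le t^q\Phi(\xi)\quad\text{for }t\ge1,\qquad L^{-1}\le\Phi(\xi)\le L\quad\text{for }|\xi|=1,
\end{equation}
where $1<p\le q<\infty$ and $L\ge1$ are arbitrary. Namely, we assume that
\begin{equation}\label{growth}
\ip{\sigma}{\xi}\ge L^{-1}\Phi(\xi)-L,\qquad \ip{\sigma}{\zeta}\le L\big(\Phi(\xi)+\Phi(\zeta)+1\big)
\end{equation}
for all $\xi,\zeta\in\R^n$ and $\sigma\in A(\xi)$. Some of the results also require strict monotonicity with a polynomial modulus: for some $m\ge1$,
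\begin{equation}\label{mon}
\ip{\sigma-\tau}{\xi-\zeta}\ge\frac1L\left(\frac{\min\{1,|\xi-\zeta|\}}{1+|\xi|+|\zeta|}\right)^{m}
\qquad\text{if }\sigma\in A(\xi),\ \tau\in A(\zeta).
\end{equation}
A \emph{solution} of \eqref{eq} is a function $u\in HW^{1,1}_{\loc}(\Omega)$ with $\Phi(\X u)\in L^1_{\loc}(\Omega)$ for which there is a measurable field $\sigma$, the \emph{flux}, satisfying
\begin{equation}\label{weak}
\sigma\in A(\X u)\ \text{ a.e.},\qquad \int_\Omega\ip{\sigma}{\X\varphi}\dx=0\quad\text{for all }\varphi\in C^\infty_c(\Omega).
\end{equation}
Two basic models satisfying \eqref{phi}--\eqref{mon} are the horizontal $p$-Laplace equation
\begin{equation}\label{plap}
\divo\big((\mu^2+|\X u|^2)^{\frac{p-2}2}\X u\big)=0,\qquad \mu\in[0,1],
\end{equation}
and the anisotropic equation
\begin{equation}\label{aniso}
\sum_{i=1}^nX_i\big(|X_iu|^{p_i-2}X_iu\big)=0,\qquad p_1,\dots,p_n\in(1,\infty).
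\end{equation}
The Euler equation of $\int\|\X u\|^p\dx$ satisfies \eqref{phi}--\eqref{growth} for every norm on $\R^n$.

\subsection{Gradient regularity}
After H\"ormander's linear theory \cite{H}, the gradient regularity for sub-elliptic equations with quadratic growth was treated by Capogna \cite{Ca1,Ca2}. For \eqref{plap} in the Heisenberg group, Mingione, Zatorska-Goldstein and Zhong \cite{MZZ}, building on \cite{D,MM}, proved Lipschitz and Calder\'on-Zygmund estimates in the dimension-free range $2\le p<4$. Zhong \cite{Z} and Mukherjee and Zhong \cite{MZ} reached the H\"older continuity of $\X u$ for all $p>1$. Their method was extended to isotropic Orlicz growth \cite{Mu}, to compact semi-simple groups \cite{DM}, and to all H\"ormander vector fields of step two by Citti and Mukherjee \cite{CM}, who point out that it does not appear to reach higher steps. These proofs differentiate the equation, and they need the eigenvalues of $DA(\xi)$ to be comparable.

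The authors of \cite{MZZ} stress that the missing vertical ellipticity makes \eqref{plap} resemble a Euclidean problem with $(p,q)$-growth. For such problems one usually needs a bound on the gap between $p$ and $q$ \cite{Ma}. A notable exception is the Euclidean version of \eqref{aniso} with $p_i\ge2$, whose bounded solutions are Lipschitz by a theorem of Bousquet and Brasco \cite{BB}. Equation \eqref{eq} has both kinds of degeneracy at once. Our first result says that neither the step nor the gap needs to be restricted.

\begin{theorem}[Lipschitz regularity]\label{lip}
Let $u$ be a bounded solution of \eqref{eq} in a ball $B_R\subset\G$, under the assumptions \eqref{phi}--\eqref{mon}. Then, with $c\equiv c(\G,p,q,m,L)$,
\[
\sup_{B_{R/2}}|\X u|\le c\Big(1+\frac1R\osc_{B_R}u\Big)^{2q/p}.
\]
\end{theorem}
Every solution of $\operatorname{div}A(DU)\ni0$ in $\R^n$ gives a solution in $\G$ that depends only on the first layer. Hence Giaquinta's example \cite{Gia} shows that the boundedness of $u$ has to be assumed. For the same reason $\X u$ cannot be better than $DU$, and strict monotonicity does not force $DU$ to be continuous \cite{Mo}. The natural question is therefore whether the group adds singularities of its own. To answer it, for $M\ge1$ and $0<t\le1$ define
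\[
\omega_\G(M,t):=\sup\Big\{\osc_{B_t}\X u\ :\ u\text{ solves \eqref{eq} in }B_1\subset\G,\ |\X u|\le M\Big\}.
\]
This is the best interior modulus of continuity for the gradient in $\G$. The quantity $\omega_{\R^n}$ is its counterpart for the Euclidean equation with the same $A$.

\begin{theorem}[Transference principle]\label{trans}
Assume \eqref{phi}--\eqref{mon}. There are $\beta\in(0,1)$ and $c$, depending only on $\G,p,q,m,L,M$, such that for $0<t\le1$
\[
\omega_{\R^n}(M,t)\le\omega_\G(M,t)\le2\,\omega_{\R^n}(M+1,t^\beta)+c\,t^\beta .
\]
Thus Lipschitz solutions obey uniform $C^1$ estimates, or uniform $C^{1,\alpha}$ estimates for some $\alpha>0$, in $\G$ if and only if they do so in $\R^n$.
\end{theorem}
By Theorem \ref{lip} this applies to all bounded solutions. For example, if in addition $A\in C^1$ and $DA$ is positive definite, then De Giorgi's theorem gives the H\"older continuity of $\X u$, whatever the step and the gap. The recent Euclidean estimates for orthotropic equations \cite{O1,O2} can be used as an input in the same way. For standard growth we obtain the following.

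\begin{cor}[Equations with $p$-growth]\label{corp}
Let $1<p\le m$, $\mu\in[0,1]$, and let $a$ be a continuous vector field with
\[
|a(\xi)|\le L(\mu+|\xi|)^{p-1},\qquad \ip{a(\xi)-a(\zeta)}{\xi-\zeta}\ge L^{-1}(\mu+|\xi|+|\zeta|)^{p-m}|\xi-\zeta|^m .
\]
Every solution $u\in HW^{1,p}(B_R)$ of $\divo a(\X u)=0$ satisfies, with $c\equiv c(\G,p,m,L)$,
\begin{equation}\label{sup}
\sup_{B_{R/2}}|\X u|\le c\left(\av_{B_R}(\mu+|\X u|)^p\dx\right)^{1/p}.
\end{equation}
Solutions of \eqref{plap} have locally H\"older continuous horizontal gradient.
\end{cor}
Estimate \eqref{sup} is the horizontal gradient bound of \cite{MZZ}, now for all $p>1$, in all Carnot groups, and with no assumption on $Da$.

\subsection{Calder\'on-Zygmund type estimates}
In $\R^n$, Koch and Sch\"affner \cite{KS} obtained gradient integrability estimates for a class of equations lacking strong monotonicity. The next result needs no strict monotonicity at all.

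\begin{theorem}[Higher integrability]\label{high}
Let $u$ be a bounded solution of \eqref{eq} in $B_R$, under the assumptions \eqref{phi}--\eqref{growth}. For every $1\le s<\infty$ there is $c\equiv c(\G,p,q,L,s)$ such that
\[
\left(\av_{B_{R/2}}\Phi(\X u)^s\dx\right)^{1/s}\le c\Big(1+\frac1R\osc_{B_R}u\Big)^{q}.
\]
\end{theorem}
As a consequence, the Calder\'on-Zygmund theorem of \cite{MZZ} holds under monotonicity and growth alone. Consider
\begin{equation}\label{eqF}
\divo\big(b(x)\sigma\big)=\divo\big(|F|^{p-2}F\big),\qquad\sigma\in A(\X u),\qquad L^{-1}\le b\le L .
\end{equation}

\begin{theorem}[Non-homogeneous equations]\label{cz}
Assume \eqref{growth} with $\Phi(\xi)=|\xi|^p$, and let $1<p<s<\infty$. There are $\eps>0$ and $c$, depending only on $\G,p,L,s$, with the following property. If $u\in HW^{1,p}(B_R)$ solves \eqref{eqF}, and the mean oscillation of $b$ on each ball contained in $B_R$ is at most $\eps$, then
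\[
\left(\av_{B_{R/2}}|\X u|^s\dx\right)^{1/s}\le c\left(\av_{B_R}(1+|\X u|)^p\dx\right)^{1/p}+c\left(\av_{B_R}|F|^s\dx\right)^{1/s}.
\]
In particular, if $b\in\mathrm{VMO}_{\loc}$ and $F\in L^s_{\loc}$, then $\X u\in L^s_{\loc}$.
\end{theorem}

\subsection{Technical approach}
The equation is never differentiated. The left increment $u(gx)-u(x)$ is a difference of two solutions, whereas $\X u$ is measured by the right increment $u(xg)-u(x)$. The two differ by an increment along a commutator, which lies in a deeper layer. The main tool, Lemma \ref{key}, says that a difference of two solutions is almost as large as its value at the origin on some large ball. It is proved by counting points in level sets against the polynomial volume growth, and it loses only powers of the data. Adding up increments inside that ball shows, layer by layer, that $u$ is almost constant in all non-horizontal directions. It then shows that halving the step of a horizontal difference quotient raises its supremum only by a summable error. The gap is handled separately. At each level $\lambda$ we compare $u$ with the solution of a penalized equation, which has standard growth, uniformly in $\lambda$, once the convex set $\{\Phi\le\lambda\}$ is made round by a linear map. This map is an automorphism after lifting to a free group.

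Several ideas are borrowed. Adding up almost maximal increments is the classical way to prove the Liouville property on nilpotent groups \cite{DyM}. The descent through the layers is used in \cite{Ca2}, iterated vertical differences in \cite{D}, and right-invariant derivatives in \cite{Ga}. Lifting is due to Rothschild and Stein \cite{RS}. Proposition \ref{core} is a flatness statement in the spirit of \cite{CF}. Section \ref{scz} follows the comparison and exit time methods of \cite{CP,AM}. We make no claim about systems or general H\"ormander vector fields, nor about the optimality of \eqref{mon} and of the exponents $2q/p$ and $\beta$.

Sections \ref{spre} and \ref{sbas} contain preliminary material. Section \ref{skey} proves the level set lemma, and Section \ref{sit} iterates it. Theorems \ref{high} and \ref{lip} are proved in Section \ref{shigh}, Theorem \ref{trans} and Corollary \ref{corp} in Section \ref{strans}, and Theorem \ref{cz} in Section \ref{scz}. Section \ref{smore} covers minimizers.

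\section{Notation, preliminaries}\label{spre}
\subsection{Conventions}
The letter $c$ denotes constants larger than one, which may change at each occurrence. Suprema and oscillations of measurable functions are essential ones. In interior estimates the ratio $1/2$ of the radii can be replaced by any number in $(0,1)$ by covering, and we do so without comment. We use the following \emph{iteration lemma} \cite[Lemma 6.1]{G}: if a bounded function $h\ge0$ satisfies $h(\rho)\le\frac12h(r)+a(r-\rho)^{-\gamma}$ for $\frac12\le\rho<r\le1$, then $h(\frac12)\le c(\gamma)a$.

\subsection{Carnot groups}
We refer to \cite{FS,HK}. The Lie algebra of $\G$ is $V_1\oplus\dots\oplus V_\kappa$, with $[V_1,V_j]=V_{j+1}$ and $V_{\kappa+1}=0$. The left-invariant fields $X_1,\dots,X_n$ form an orthonormal basis of $V_1$. The case $\kappa=1$ is $\R^n$. We write $0$ for the identity, $\delta_r$ for the dilations, $d$ for the Carnot-Carath\'eodory distance, and $|x|=d(0,x)$. The distance is left-invariant and geodesic, so $|xx'|\le|x|+|x'|$ and $|x^{-1}|=|x|$. Haar measure is bi-invariant, and the open balls satisfy $|B_r(x)|=r^Q|B_1|$. Balls are centered at $0$ unless otherwise stated. The space $HW^{1,s}$ consists of the functions with $u,\X u\in L^s$, and $HW^{1,s}_0$ is the closure of $C_c^\infty$ in it.

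For $y\in\R^n$ let $\e^y=\exp(\sum y_iX_i)$, so that $|\e^y|=|y|$. Let $\G_j=\exp(V_j\oplus\dots\oplus V_\kappa)$. The first layer projection $\pi\colon\G\to\R^n$ is a $1$-Lipschitz homomorphism with kernel $\G_2$. We need the following facts.
\begin{itemize}
\item[(G1)] $|\exp(Z_1+\dots+Z_\kappa)|$ is comparable to $\sum_j|Z_j|^{1/j}$, where $Z_j\in V_j$.
\item[(G2)] If $g\in\G_j$ and $x\in\G$, then $g^{-1}x^{-1}gx\in\G_{j+1}$.
\item[(G3)] Each $x$ is a product of at most $c(\G)$ factors $\e^{y}$ with $|y|\le|x|$; see \cite[Lemma 1.40]{FS}.
\item[(G4)] Poincar\'e's inequality $\int_{B_r}|f-(f)_{B_r}|\dx\le cr\int_{B_r}|\X f|\dx$ holds, where $(f)_{B_r}$ is the average. For $s>Q$, Morrey's inequality $|f(x)-f(x')|\le c\,d(x,x')^{1-Q/s}\|\X f\|_{L^s(B_r)}$ holds for $x,x'\in B_r$.
\end{itemize}

\subsection{Scaling and lifting}
If $u$ is a solution, so is $x\mapsto u(x_0\delta_rx)/r$, with the same $A$. The function $-u$ solves the equation with $-A(-\xi)$, which satisfies the same assumptions.

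\begin{lemma}\label{lift}
Let $\Pi\colon\G'\to\G$ be a homomorphism of Carnot groups taking the generators $X_1',\dots,X_n'$ to $X_1,\dots,X_n$. Then $\Pi(B'_r)=B_r$. If $u$ solves \eqref{eq} in $\Omega$, then $u\circ\Pi$ solves it in $\Pi^{-1}(\Omega)$, with gradient $(\X u)\circ\Pi$ and flux $\sigma\circ\Pi$. For $f\ge0$,
\[
\int_{B_{1/2}}f\dx\le c\int_{B'_{3/4}}f\circ\Pi\dx,\qquad\int_{B'_1}f\circ\Pi\dx\le c\int_{B_1}f\dx .
\]
\end{lemma}
\begin{proof}
Horizontal curves project and lift with the same length, which gives the first claim. For $\varphi$ defined on $\G'$ put $\bar\varphi(\Pi x)=\int_{\ker\Pi}\varphi(hx)\,dh$. With suitably normalized Haar measures, $\int_{\G'}(f\circ\Pi)\varphi=\int_\G f\bar\varphi$, and $X_i\bar\varphi=\overline{X_i'\varphi}$ by left invariance. This gives the second claim. For the inequalities, take for $\varphi$ the indicator function of $B'_{3/4}$ or of $B'_1$.
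\end{proof}

\subsection{Algebraic inequalities}
\begin{lemma}
Assume \eqref{phi}--\eqref{growth}. For $\sigma\in A(\xi)$, $\tau\in A(\zeta)$ and $t\ge1$,
\begin{gather}
|\ip\sigma\zeta|\le Lt^{-1}(\Phi(\xi)+1)+Lt^{q-1}\Phi(\zeta),\label{young}\\
|\xi|^p+|\sigma|^{q/(q-1)}\le c(\Phi(\xi)+1),\qquad\Phi(\xi)\le L\max\{1,|\xi|^q\},\label{size}\\
\Phi(\xi)\le c_1\big(\ip{\sigma-\tau}{\xi-\zeta}+\Phi(\zeta)+1\big),\label{coarse}
\end{gather}
where $c,c_1$ depend only on $p,q,L$.
\end{lemma}
\begin{proof}
Using \eqref{growth} with $\pm t\zeta$ gives \eqref{young}. The bounds on $|\xi|^p$ and $\Phi$ follow from \eqref{phi}. The bound on $\sigma$ follows by optimizing \eqref{growth} over $\zeta$ parallel to $\sigma$. Using \eqref{growth} for $\tau$ and $\xi/t$ gives $\ip\tau\xi\le Lt(\Phi(\zeta)+1)+Lt^{1-p}\Phi(\xi)$. To get \eqref{coarse}, expand the scalar product and use this inequality and \eqref{young} with $t$ large.
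\end{proof}
We say that $A$ has \emph{standard growth} if \eqref{growth} holds with $\Phi(\xi)=|\xi|^q$ and some $L$. Equivalently, $\ip\sigma\xi\ge c^{-1}|\xi|^q-c$ and $|\sigma|\le c(1+|\xi|)^{q-1}$. If $A$ satisfies \eqref{phi}--\eqref{growth} and $a$ is a continuous monotone field with standard growth, then $A+a$ is maximal monotone, and by \eqref{size} it has standard growth.

\section{Basic regularity}\label{sbas}
In this section we assume \eqref{phi}--\eqref{growth}. Let $f_j(x)=\int\varrho_j(g)f(gx)\,dg$, where $\varrho_j$ is a smooth approximate identity. Then $\X f_j=(\X f)_j$, and $\Phi(\X f_j)\le(\Phi(\X f))_j$ by Jensen's inequality. If $\Phi(\X f)\in L^1_{\loc}$, Vitali's convergence theorem therefore gives
\begin{equation}\label{moll}
\Phi(\X f_j-\X f)\to0\quad\text{in }L^1_{\loc}.
\end{equation}
By \eqref{young}, it follows that \eqref{weak} holds for all compactly supported $\varphi\in HW^{1,1}$ with $\Phi(\X\varphi)\in L^1$.

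\begin{lemma}\label{cacc}
A bounded solution in $B_{2r}$ satisfies
\[
\av_{B_r}\Phi(\X u)\dx\le c\Big(1+\frac1r\osc_{B_{2r}}u\Big)^q .
\]
\end{lemma}
\begin{proof}
Test with $\eta^q(u-\inf u)$, where $\eta$ is a standard cut-off function, and let $\zeta=q(u-\inf u)\X\eta$. By \eqref{young} and \eqref{phi}, $\eta^q|\ip{\sigma}{\zeta/\eta}|\le Lt^{-1}\eta^q(\Phi(\X u)+1)+Lt^{q-1}\Phi(\zeta)$. Take $t=2L^2$ and absorb.
\end{proof}

The next result is the sub-elliptic De Giorgi-Moser theorem \cite{CDG,Lu}, combined with Poincar\'e's inequality. Its proof uses only the two pointwise inequalities between $\sigma$ and $\X u$. For $q>Q$ it follows from (G4) and Lemma \ref{cacc}.

\begin{theorem}\label{dg}
If $A$ has standard growth, solutions are continuous. There are $\alpha\in(0,1)$ and $c$, depending only on $\G,q,L$, such that a solution in $B_r$ satisfies, for $\rho\le r$,
\[
\osc_{B_\rho}u\le c\Big(\frac\rho r\Big)^\alpha\Big(r+\osc_{B_r}u\Big),\qquad
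\osc_{B_{r/2}}u\le cr\left(\av_{B_r}(1+|\X u|)^q\dx\right)^{1/q}.
\]
\end{theorem}

\begin{lemma}\label{dir}
Let $A$ have standard growth, let $B$ be a ball and $u_0\in HW^{1,q}(B)$. There is a solution $w\in u_0+HW^{1,q}_0(B)$. For any $\Phi$ as in \eqref{phi}--\eqref{growth} it satisfies $\int_B\Phi(\X w)\le c(q,L)\int_B(\Phi(\X u_0)+1)$. If $A$ is strictly monotone, then $\inf u_0\le w\le\sup u_0$.
\end{lemma}
\begin{proof}
The operator $\varphi\mapsto-\divo A(\X u_0+\X\varphi)$ from $HW^{1,q}_0(B)$ to its dual is maximal monotone and coercive. It is therefore onto by Browder's theorem; see \cite{CDD} for this abstract argument with multivalued $A$. The energy bound follows by testing with $w-u_0$ and using \eqref{young}. Let $\tau$ be the flux of $w$, let $k=\sup u_0$ and fix $\tau_0\in A(0)$. Testing with $(w-k)_+$ gives $\int_{\{w>k\}}\ip{\tau-\tau_0}{\X w}\dx=0$, so $(w-k)_+=0$. The lower bound is similar.
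\end{proof}

\section{Caccioppoli type inequalities and level sets}\label{skey}
The following lemma replaces the strong maximum principle. In the applications $v$ is a difference of two solutions, and $\D$ is the corresponding left-hand side of \eqref{mon}.

\begin{lemma}\label{key}
Let $\alpha\in(0,1]$. There is $N_0\equiv N_0(\G,p,m,\alpha)$ with the following property. Let $\La\ge2$ and $R=\La^{N_0}$. Suppose that $v\in HW^{1,1}_{\loc}(B_R)$ and measurable functions $\D\ge0$, $H\ge1$ satisfy
\begin{gather}
|v(x)-v(x')|\le\La\,d(x,x')^\alpha\ \text{ if }d(x,x')\le1,\qquad\int_{B_1(x)\cap B_R}H\le\La\label{k1}
\end{gather}
for $x,x'\in B_R$, and
\begin{gather}
|\X v|^p\le H,\qquad\La\D\ge\big(\min\{1,|\X v|\}/H\big)^m\qquad\text{a.e.},\label{k2}\\
\int_{\{k<v<k+1\}}\eta\,\D\dx\le\int_{\{v>k\}}|\X\eta|\,H\dx\label{k3}
\end{gather}
for all $k\ge v(0)-1/\La$ and all Lipschitz $\eta\ge0$ with compact support in $B_R$. Then there is a ball $B_\La(x)\subset B_R$ on which $v\ge v(0)-1/\La$.
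\end{lemma}
\begin{proof}
The exponents $N_1,N_2,\dots$ depend only on $\G,p,m,\alpha$. Since $\La\ge2$, constants can be absorbed in powers of $\La$. Let $I=2Q+3$ and $\theta=1/(I\La)$. Let $\rho\ge4\La$ be a power of $\La$ to be chosen, and take $N_0$ such that $R\ge(I+1)\rho$. For $1\le i\le I$ put
\[
k_i=v(0)-i\theta,\qquad E_i=B_{i\rho}\cap\{v>k_i\}.
\]
Let $\mathcal N_i$ be a maximal subset of $E_i$ whose points have mutual distance at least $1$, and let $n_i$ be its cardinality. The unit balls centered on $\mathcal N_i$ cover $E_i$, and the balls of radius $1/2$ are disjoint. Hence
\begin{equation}\label{count}
n_1\ge1,\qquad n_I\le c\rho^Q,\qquad\int_{E_i}H\dx\le\La n_i .
\end{equation}
Assume that the conclusion is false. Fix $i<I$ and let $S=\{k_{i+1}<v<k_i\}$.

\emph{Step 1: Each point of $E_i$ costs energy.} Let $x\in E_i$ and $B=B_{2\La}(x)$. By assumption there is $x'\in B_\La(x)$ with $v(x')<k_I\le k_{i+1}$. The function $f=\min\{(v-k_{i+1})_+,\theta\}$ equals $\theta$ at $x$ and vanishes at $x'$. With $r=(\theta/4\La)^{1/\alpha}$, \eqref{k1} gives $f\ge3\theta/4$ on $B_r(x)$ and $f\le\theta/4$ on $B_r(x')$. Thus $\int_B|f-(f)_B|\ge\theta|B_r|/4$, and Poincar\'e's inequality yields
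\[
\int_{B\cap S}|\X v|\dx\ge\La^{-N_1}.
\]
For every $t\ge1$ we have
\[
|\X v|\le t^{-1}+t^{1/p-1}H+\La t^{2m+1}\D .
\]
Indeed, by \eqref{k2} the second term bounds $|\X v|$ where $H>t$, and the third does so where $H\le t$ and $|\X v|>1/t$. Moreover $|B|+\int_BH\le c\La^{Q+1}$. Taking $t=\La^{N_2}$ with $N_2$ large, we find
\begin{equation}\label{cost}
\int_{B_{2\La}(x)\cap S}\D\dx\ge\La^{-N_3}\qquad\text{for all }x\in E_i .
\end{equation}

\emph{Step 2: The level sets grow too fast.} The balls $B_{2\La}(x)$ with $x\in\mathcal N_i$ overlap at most $c\La^Q$ times, and they lie in $B_{(i+1/2)\rho}$. Take $\eta$ equal to one on this ball, supported in $B_{(i+1)\rho}$, with $|\X\eta|\le4/\rho$. By \eqref{cost}, \eqref{k3} with $k=k_{i+1}$, and \eqref{count},
\[
n_i\La^{-N_3}\le c\La^Q\int_S\eta\D\dx\le\frac{c\La^Q}\rho\int_{E_{i+1}}H\dx\le\frac{c\La^{Q+1}}\rho\,n_{i+1}.
\]
So $n_{i+1}\ge\rho\La^{-N_4}n_i$, where $N_4$ does not depend on $\rho$. If $\rho\ge\La^{2N_4}$, then $n_I\ge\rho^{(I-1)/2}=\rho^{Q+1}$. This contradicts \eqref{count} when $\rho=\La^{N_5}$ and $N_5$ is large.
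\end{proof}

\section{Iteration}\label{sit}
In this section we assume \eqref{phi}--\eqref{mon} and fix $\alpha\in(0,1]$.

\subsection{Iteration over the layers}
\begin{definition}
Let $\La\ge2$. A continuous solution $u$ in $B_{R+2}$ is \emph{$\La$-controlled on $B_R$} if for all $x\in B_R$
\[
\int_{B_1(x)}(|\X u|^p+|\sigma|)\le\La,\qquad|u(x')-u(x)|\le\La\,d(x,x')^\alpha\quad\text{when }d(x,x')\le1 .
\]
\end{definition}

\begin{prop}\label{layers}
For each $\ell\ge1$ there is $N\equiv N(\G,p,m,L,\alpha,\ell)$ such that every solution which is $\La$-controlled on $B_{\La^N}$ satisfies
\begin{gather}
|u(xz)-u(x)|\le\La^{-\ell}\qquad\text{for }x\in B_{\La^\ell},\ z\in\G_2\cap B_{\La^\ell},\label{vert}\\
u(\e^y)-u(0)\le\frac12\sup_{x\in B_{\La^N}}\big[u(x\e^{2y})-u(x)\big]+\frac1\La\qquad\text{for }|y|\le1.\label{hor}
\end{gather}
\end{prop}
\begin{proof}
Let $(\mathbf V_j)$ be the assertion that for every $\ell$ there is $N$ such that \eqref{vert} holds with $\G_j$ in place of $\G_2$, for all $\La\ge2$ and all solutions that are $\La$-controlled on $B_{\La^N}$. The assertion $(\mathbf V_{\kappa+1})$ is trivial. We assume $(\mathbf V_{j+1})$ for some $j\ge1$, and we enlarge $N$ finitely many times below.

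\emph{Step 1: Adding up increments.} Let $g\in\G_j$ with $|g|\le1$, and set
\begin{gather*}
v(x)=u(gx)-u(x),\qquad\D(x)=\ip{\sigma(gx)-\sigma(x)}{\X v(x)},\\
H(x)=\big(1+|\X u(gx)|+|\X u(x)|\big)^p+|\sigma(gx)|+|\sigma(x)| .
\end{gather*}
Subtract the equations for $u(g\,\cdot)$ and $u$, and test with $\eta\min\{(v-k)_+,1\}$. This gives \eqref{k3}. Let $\La'=\La^{\ell_0}$ with $\ell_0\equiv\ell_0(\G,p,L)$ large, and $R'=(\La')^{N_0}$. By the control on $u$ and by \eqref{mon}, conditions \eqref{k1}--\eqref{k2} hold on $B_{R'}$ with $\La'$ in place of $\La$. Lemma \ref{key} provides a ball $B_{\La'}(x)\subset B_{R'}$ on which $v\ge u(g)-u(0)-1/\La'$.

For $x'$ in this ball write $gx'=x'gz$. By (G2), $z\in\G_{j+1}$, and $|z|\le2R'+2$. We apply $(\mathbf V_{j+1})$ at the point $x'g$, with $\ell$ so large that $\La^\ell>2R'+2$. It gives $|u(gx')-u(x'g)|\le1/\La'$, so that
\[
u(x'g)-u(x')\ge u(g)-u(0)-2/\La'\qquad\text{for }x'\in B_{\La'}(x).
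\]
Summing over $x'=x,xg,\dots,xg^{k-1}$ we obtain
\begin{equation}\label{sum}
u(g)-u(0)\le\frac{u(xg^k)-u(x)}k+\frac2{\La'}\qquad\text{for }1\le k<\La'.
\end{equation}

\emph{Step 2: The case $j\ge2$.} Now $|g^k|\le c\sqrt k$ by (G1). Dividing a geodesic from $x$ to $xg^k$ into arcs of length at most one gives $u(xg^k)-u(x)\le c\La\sqrt k$. Take $k=\lfloor\La'/2\rfloor$ in \eqref{sum}, and repeat the argument for $-u$. If $\ell_0$ is large, we get
\begin{equation}\label{unit}
|u(g)-u(0)|\le1/\La\qquad\text{for }g\in\G_j,\ |g|\le1 .
\end{equation}
By (G1), every $z=\exp Z\in\G_j\cap B_{\La^\ell}$ can be written as $g^k$, with $g=\exp(Z/k)$, $|g|\le1$ and $k\le c\La^{\kappa\ell}$. A $\La$-controlled solution is also $\La^{\ell'}$-controlled for $\ell'\ge1$. After enlarging $N$ we may thus apply \eqref{unit}, with $\La^{\ell'}$ in place of $\La$, to the translates $u(xg^i\,\cdot)$ with $x\in B_{\La^\ell}$ and $0\le i<k$. Summing gives $|u(xz)-u(x)|\le c\La^{\kappa\ell-\ell'}$. For $\ell'$ large this is $(\mathbf V_j)$.

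By induction $(\mathbf V_2)$ holds, and this is \eqref{vert}. Step 1 now applies with $j=1$, and \eqref{sum} with $g=\e^y$ and $k=2$ gives \eqref{hor}.
\end{proof}

\subsection{Iteration over the scales}
\begin{definition}
Let $K\ge1$. A continuous solution $u$ in $\Omega$ is \emph{$K$-regular} if, for every ball $B_{2r}(x)\subset\Omega$ and with $W=1+r^{-1}\osc_{B_{2r}(x)}u$,
\[
\frac1{r^{Q}}\int_{B_r(x)}(|\X u|^p+|\sigma|)\le KW^K,\qquad
\frac{|u(x')-u(x)|}r\le KW^K\Big(\frac{d(x,x')}r\Big)^\alpha
\]
whenever $d(x,x')\le r$.
\end{definition}
We write
\[
\Delta_y(r,\rho)=\sup_{x\in B_\rho}\frac{u(x\e^{ry})-u(x)}r .
\]

\begin{prop}\label{core}
There are $\delta\in(0,1)$ and $c_0$, depending only on $\G,p,m,L,\alpha,K$, with the following property. Let $u$ be a $K$-regular solution in $B_1$. Let $M\ge1$ and $r>0$ satisfy $c_0Mr^\delta\le1$, and suppose that
\begin{equation}\label{start}
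|u(x\e^{ry})-u(x)|\le Mr\qquad\text{for }x\in B_{3/4},\ |y|\le1 .
\end{equation}
Then
\begin{equation}\label{slope}
\ip{\X u}y\le\Delta_y(r,3/4)+c_0r^\delta\qquad\text{a.e. in }B_{1/2},\text{ for all }|y|\le1 .
\end{equation}
In particular $|\X u|\le M+1$ in $B_{1/2}$.
\end{prop}
\begin{proof}
Take $N\ge1$ from Proposition \ref{layers} with $\ell=1$, and put
\[
\delta=\frac1{2NK},\qquad r_i=2^{-i}r,\qquad\La_i=r_i^{-1/(2N)},\qquad\rho_0=\frac34,\quad\rho_i=\rho_{i-1}-2\sqrt{r_i}.
\]
For $c_0$ large we have $\rho_i>1/2$, $\La_i\ge(c_0M)^K\ge2$ and $\sum_i\La_i^{-1}\le c_0r^\delta\le1$. We claim that, both for $u$ and for $-u$,
\begin{equation}\label{step}
\Delta_y(r_i,\rho_i)\le\Delta_y(r_{i-1},\rho_{i-1})+\La_i^{-1}\qquad\text{for }|y|\le1,\ i\ge1 .
\end{equation}
Suppose that this holds for the indices smaller than $i$. Then \eqref{start} gives $|u(x\e^{r_{i-1}y})-u(x)|\le(M+1)r_{i-1}$ for $x\in B_{\rho_{i-1}}$ and $|y|\le1$. Let $x_0\in B_{\rho_i}$ and $d(x,x_0)<\sqrt{r_i}$. By (G3), each point of $B_{2r_i}(x)$ is reached from $x$ by at most $c(\G)$ horizontal segments of length at most $r_{i-1}$. Since $r$ is small, they stay in $B_{\rho_{i-1}}$. Hence
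\[
\osc_{B_{2r_i}(x)}u\le c(\G)Mr_i .
\]
We have $r_i\La_i^N=\sqrt{r_i}$, and $K(1+c(\G)M)^K\le\La_i$ if $c_0$ is large. By $K$-regularity, the solution $x\mapsto u(x_0\delta_{r_i}x)/r_i$ is therefore $\La_i$-controlled on $B_{\La_i^N}$. Applying \eqref{hor} to it and to its negative proves \eqref{step}.

Summing \eqref{step} gives $\Delta_y(r_i,1/2)\le\Delta_y(r,3/4)+c_0r^\delta$. As $i\to\infty$ the difference quotients converge to $\ip{\X u}y$ in the sense of distributions, and \eqref{slope} follows.
\end{proof}

If $A$ has standard growth, so that we may take $p=q$, then Lemma \ref{cacc} and Theorem \ref{dg} show that all solutions are $K$-regular, with $K$ and $\alpha$ depending only on $\G,q,L$. Taking $M=1$ and scaling, we obtain:

\begin{cor}\label{flat}
Let $A$ have standard growth and satisfy \eqref{mon}. There is $\eps_0\equiv\eps_0(\G,q,m,L)>0$ such that every solution with $\osc_{B_R}u\le\eps_0R$ satisfies $|\X u|\le2$ in $B_{R/2}$.
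\end{cor}
It is essential for what follows that the bound $2$ does not depend on $m$ and $L$.

\section{Higher integrability and Lipschitz estimates}\label{shigh}
\begin{proof}[Proof of Theorem \ref{high}]
We may assume that $R=1$ and $s>q/p$. By Lemma \ref{lift} we may also assume that $\G$ is the free Carnot group with $n$ generators and step $\kappa$. Every invertible linear map $S$ of $\R^n$ then extends to an automorphism $\Theta_S$ of $\G$ with $\Theta_S\e^y=\e^{Sy}$. It has constant Jacobian, and $|\Theta_Sx|\le\|S\|\,|x|$. Put
\[
f=\Phi(\X u),\qquad W=1+\osc_{B_1}u,\qquad k=q(s+1).
\]
Let $P$ be the convex function on $\R^n$ given by $P(\xi)=\int_0^{|\xi|}\min\{t^{k-1},t^{q-1}\}\,dt$. The field $DP$ has standard growth. It also satisfies \eqref{mon} with $m=k$ and a suitable constant. Indeed, $D^2P(\xi)\ge c^{-1}\min\{|\xi|^{k-2},|\xi|^{q-2}\}$, and at least half of the segment $[\xi,\zeta]$ is at distance at least $|\xi-\zeta|/4$ from the origin.

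In Steps 1--3 we assume that $\X u$ is bounded in $B_1$. Fix $\frac12\le\rho<r\le1$ and $\eps\in(0,1)$, and let
\[
\lambda\ge\lambda_0:=\Big(\frac{c_*W}{r-\rho}\Big)^q ,
\]
where $c_*\ge L$ will be chosen depending on $\eps$.

\emph{Step 1: Normalization at level $\lambda$.} By John's ellipsoid theorem there is an invertible linear map $T$ such that
\[
\{|T^{-1}\xi|\le1\}\subset\{\Phi(\xi)\le\lambda\}\subset\{|T^{-1}\xi|\le\sqrt n\}.
\]
From \eqref{phi} we infer
\begin{equation}\label{john}
\|T^{-1}\|\le c\lambda^{-1/q},\qquad|T^{-1}\xi|\le\sqrt n\max\Big\{\Big(\frac{\Phi(\xi)}\lambda\Big)^{1/p},\Big(\frac{\Phi(\xi)}\lambda\Big)^{1/q}\Big\}.
\end{equation}
The pair $\tilde\Phi(\xi)=\lambda^{-1}\Phi(T\xi)$, $\tilde A(\xi)=\lambda^{-1}T^tA(T\xi)$ satisfies \eqref{phi}--\eqref{growth} with constant $\max\{L,n^{q/2}\}$. Hence $\tilde A+\eps DP$ has standard growth and satisfies \eqref{mon}, with constants that depend on $\eps$ but not on $\lambda$.

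\emph{Step 2: Comparison.} Let $P_\lambda(\xi)=\lambda P(T^{-1}\xi)$. By Lemma \ref{dir} there is a solution $w\in u+HW_0^{1,q}(B_r)$ of the equation with $A+\eps DP_\lambda$, and $\osc w\le W$. Its flux is $\tau+\eps DP_\lambda(\X w)$, with $\tau\in A(\X w)$.

For $x_0\in B_\rho$ set $\tilde w(x)=w(x_0\Theta_Sx)$, where $S=(T^{-1})^t$. Then $\X\tilde w(x)=T^{-1}\X w(x_0\Theta_Sx)$, and $\tilde w$ solves the equation with $\tilde A+\eps DP$ in the ball of radius
\[
\frac{r-\rho}{\|T^{-1}\|}\ge\frac{c_*W}c .
\]
For $c_*\equiv c_*(\G,p,q,L,s,\eps)$ large, Corollary \ref{flat} gives $|\X\tilde w|\le2$ near the origin. Since $x_0$ is arbitrary,
\begin{equation}\label{wbound}
\Phi(\X w)\le2^q\lambda\qquad\text{in }B_\rho .
\end{equation}
Let $\D=\ip{\sigma-\tau}{\X u-\X w}\ge0$. Testing both equations with $u-w$ and using the convexity of $P_\lambda$, we get
\[
\int_{B_r}\D\dx=\eps\int_{B_r}\ip{DP_\lambda(\X w)}{\X u-\X w}\dx\le\eps\int_{B_r}P_\lambda(\X u)\dx .
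\]
Let $c_2=2^{q+2}c_1$. By \eqref{coarse} and \eqref{wbound}, $f\le2c_1\D$ on $B_\rho\cap\{f>c_2\lambda\}$. Since $P(\xi)\le\min\{|\xi|^k,|\xi|^q\}$, \eqref{john} now gives
\begin{equation}\label{good}
\int_{B_\rho\cap\{f>c_2\lambda\}}f\dx\le c\,\eps\lambda\int_{B_r}\min\Big\{\Big(\frac f\lambda\Big)^{s+1},\Big(\frac f\lambda\Big)^{q/p}\Big\}\dx .
\end{equation}
Neither $c$ nor $c_2$ depends on $\eps$.

\emph{Step 3: Integration over the levels.} Multiply \eqref{good} by $\lambda^{s-2}$ and integrate over $\lambda>\lambda_0$. Since $q/p<s<s+1$, the right-hand side gives at most $c\eps\int_{B_r}f^s$. The left-hand side gives at least $c^{-1}\int_{B_\rho\cap\{f>2c_2\lambda_0\}}f^s$. Therefore
\[
\int_{B_\rho}f^s\dx\le c_3\eps\int_{B_r}f^s\dx+c\Big(\frac{c_*W}{r-\rho}\Big)^{qs},
\]
with $c_3$ independent of $\eps$. Choose $\eps=1/(2c_3)$, which also fixes $c_*$. The iteration lemma yields $\int_{B_{1/2}}f^s\le cW^{qs}$. This proves the theorem for locally Lipschitz solutions.

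\emph{Step 4: Approximation.} Let $u$ be any bounded solution, let $B=B_{3/4}$, and let $u_j$ be the mollifications of Section \ref{sbas}. Choose $\nu_j\in(0,1]$ with $\nu_j\int_B|\X u_j|^q\to0$. The maps $A_j(\xi)=A(\xi)+\nu_j|\xi|^{q-2}\xi$ satisfy \eqref{phi}--\eqref{growth} with $\Phi_j=\Phi+\nu_j|\cdot|^q$, uniformly in $j$. Let $w_j\in u_j+HW^{1,q}_0(B)$ be the corresponding solutions, and let $\tau_j\in A(\X w_j)$ be the first part of their fluxes. By Lemma \ref{dir}, $\osc w_j\le W$ and $\int_B\Phi(\X w_j)$ is bounded.

For fixed $j$, the maps $M^{1-q}A_j(M\xi)$ have standard growth and satisfy \eqref{mon}, uniformly in $M\ge1$. Corollary \ref{flat}, applied to $w_j/M$ with $M$ large, shows that $w_j$ is locally Lipschitz. By Step 3,
\[
\int_{B_{1/2}}\Phi(\X w_j)^s\dx\le cW^{qs}.
\]
Let $\D_j=\ip{\sigma-\tau_j}{\X u-\X w_j}\ge0$. By \eqref{size}, $\sigma\in L^{q/(q-1)}(B)$. We may thus test both equations with $u_j-w_j$, which gives
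\[
\int_B\D_j\dx\le\nu_j\int_B|\X u_j|^q\dx+\int_B|\ip{\sigma-\tau_j}{\X u-\X u_j}|\dx .
\]
The last integral tends to zero: use \eqref{young} and \eqref{moll}, letting first $j\to\infty$ and then $t\to\infty$. So $\D_j\to0$ a.e. along a subsequence. By \eqref{coarse}, $(f-c_1\D_j)_+\le c_1(\Phi(\X w_j)+1)$, and Fatou's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
Let $R=1$ and $W=1+\osc_{B_1}u$. Apply Theorem \ref{high} on every ball contained in $B_1$, together with \eqref{size} and Morrey's inequality with exponent $2Q$. This shows that $u$ is $K$-regular with $\alpha=1/2$ and $K\equiv K(\G,p,q,L)$. Let $\delta$ and $c_0$ be the corresponding constants of Proposition \ref{core}.

Use Theorem \ref{high} and Morrey's inequality once more, now with exponent $2Q/\delta$. For every $r\le1/8$ we obtain \eqref{start} with $M=c_4W^{q/p}r^{-\delta/2}$, where we may take $c_4\ge8$. Define $r$ by $r^{-\delta/2}=c_0c_4W^{q/p}$. Then $c_0Mr^\delta=1$, and Proposition \ref{core} gives $|\X u|\le M+1\le cW^{2q/p}$ in $B_{1/2}$.
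\end{proof}

\section{The transference principle}\label{strans}
In this section $\BB_r$ denotes a Euclidean ball of $\R^n$ centered at the origin.

\begin{proof}[Proof of Theorem \ref{trans}]
The first inequality follows from Lemma \ref{lift} applied to $\pi$. For the second, let $u$ be a solution in $B_1$ with $|\X u|\le M$. All constants and exponents may now depend on $M$. The map
\[
\hat A(\xi)=A(\xi)+(|\xi|-M-1)_+^{q-1}\frac\xi{|\xi|}
\]
has standard growth, satisfies \eqref{mon}, and agrees with $A$ for $|\xi|\le M+1$. Given an $M$-Lipschitz function $V$ on $\R^n$, Lemma \ref{dir} provides a solution of
\begin{equation}\label{euc}
\operatorname{div}\hat A(DU)\ni0\ \text{ in }\BB_1,\qquad U=V\ \text{ on }\partial\BB_1 .
\end{equation}
By the energy bound and the classical global H\"older estimate \cite[Chapter 7]{G}, there are $\alpha\in(0,1)$ and $c$, independent of $V$, such that
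\begin{equation}\label{Uest}
\|DU\|_{L^q(\BB_1)}+[U]_{C^{0,\alpha}(\overline{\BB}_1)}\le c .
\end{equation}
For this $\alpha$ take $N_0$ from Lemma \ref{key}, and take $N\ge1$ from Proposition \ref{layers} with $\ell=N_0+2$. Let $\La$ be large, and put
\[
\eps=1/\La,\qquad r=\La^{-N-1},\qquad u_r(x)=u(\delta_rx)/r .
\]
Since $|\X u_r|\le M$, the solution $u_r$ is $\La$-controlled on $B_{\La^N}$. So \eqref{vert} holds for $u_r$.

\emph{Step 1: Boundary values.} For $y,y'\in\overline\BB_1$ we have $\e^{y'}=\e^y\e^{y'-y}z$ with $z\in\G_2$ and $|z|\le4$. Therefore
\begin{equation}\label{almost}
|u_r(\e^y)-u_r(\e^{y'})|\le M|y-y'|+\eps .
\end{equation}
The $M$-Lipschitz function $V(y)=\min_{|y'|\le1}\{u_r(\e^{y'})+M|y-y'|\}$ thus satisfies $|V(y)-u_r(\e^y)|\le\eps$ on $\overline\BB_1$. Writing $x=\e^{\pi x}z$ and using \eqref{vert} again, we find
\begin{equation}\label{close}
|u_r(x)-V(\pi x)|\le2\eps\qquad\text{if }|\pi x|\le1,\ |x|\le\La^{N_0+1}.
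\end{equation}
Let $U$ solve \eqref{euc} with this $V$, and let $\Sigma$ be its flux.

\emph{Step 2: Comparison in a cylinder.} We claim that
\begin{equation}\label{comp}
|u_r(\e^y)-U(y)|\le4\eps\qquad\text{for }y\in\BB_1 .
\end{equation}
In $B_{\La^{N_0+1}}$ define $v=(u_r-U\circ\pi-3\eps)_+$ on the cylinder $\mathcal C=\pi^{-1}(\BB_1)$, and $v=0$ elsewhere. By \eqref{close} and \eqref{Uest}, $v$ vanishes near $\partial\mathcal C$, and $|v(x)-v(x')|\le c\,d(x,x')^\alpha$ when $d(x,x')\le1$. Let $\sigma_r$ be the flux of $u_r$. On $\{v>0\}$ set
\[
\D=\ip{\sigma_r-\Sigma\circ\pi}{\X v},\qquad H=(1+M+|DU|\circ\pi)^p+|\sigma_r|+|\Sigma|\circ\pi,
\]
and set $\D=0$, $H=1$ elsewhere. By Lemma \ref{lift} and \eqref{Uest}, the integral of $H$ over any unit ball is at most $c$. Both $u_r$ and $U\circ\pi$ solve the equation with $\hat A$ in $\mathcal C$. Hence \eqref{k1}--\eqref{k2} hold for $\La$ large. For $k\ge0$ the test function $\eta\min\{(v-k)_+,1\}$ has compact support in $\mathcal C$, so \eqref{k3} holds for these $k$.

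Suppose that $v(\e^y)>\eps$ for some $y\in\BB_1$. Lemma \ref{key}, centered at $\e^y$, gives a ball of radius $\La$ on which $v>0$. Its projection is a Euclidean ball of radius $\La$ contained in $\BB_1$, which is absurd. This proves one half of \eqref{comp}, and the other half is symmetric.

\emph{Step 3: $U$ solves the original equation.} By \eqref{almost} and \eqref{comp}, $|U(y)-U(y')|\le M|y-y'|+9\eps$. Apply Proposition \ref{core} to $U$, in the group $\R^n$, with the map $\hat A$, at the scale $h:=\sqrt\eps$. For $\La$ large it gives
\[
|DU|\le M+9h+c_0h^\delta\le M+1\qquad\text{in }\BB_{1/2}.
\]
So $\operatorname{div}A(DU)\ni0$ in $\BB_{1/2}$, and there is $\xi\in\R^n$ such that
\[
|DU-\xi|\le\omega:=\omega_{\R^n}(M+1,2h)\qquad\text{in }\BB_h .
\]

\emph{Step 4: Back to $u$.} By \eqref{comp} and \eqref{vert}, $|u_r-U\circ\pi|\le5\eps$ in $B_1$. Thus $u_{rh}(x)=u_r(\delta_hx)/h$ differs from $U(h\pi x)/h$ by at most $5h$ in $B_1$. Its difference quotients therefore satisfy
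\[
\Delta_y(\sqrt h,3/4)\le\ip\xi y+\omega+10\sqrt h\qquad\text{for }|y|\le1 .
\]
Since $|\X u_{rh}|\le M$, this solution is $K$-regular for some $K$ depending only on the data and $M$, and it satisfies \eqref{start}. Proposition \ref{core}, at the scale $\sqrt h$, gives $|\X u_{rh}-\xi|\le\omega+ch^{\delta/2}$ in $B_{1/2}$. In other words, for all $\La\ge c$ and $t=\frac12\La^{-N-3/2}$,
\[
\osc_{B_t}\X u\le2\,\omega_{\R^n}(M+1,2\La^{-1/2})+c\La^{-\delta/4}.
\]
This is the assertion for small $t$, with $\beta=\delta/(4N+6)$. For the remaining $t$ it follows from $\osc\X u\le2M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corp}]
Let $M^p$ be the average of $(\mu+|\X u|)^p$ over $B_R$. We may assume that $M>0$. Since $M\ge\mu$, the field $M^{1-p}a(M\xi)$ satisfies \eqref{growth}--\eqref{mon} with $\Phi=|\cdot|^p$ and constants depending only on $p,m,L$. The function $u/M$ solves the corresponding equation, and Theorem \ref{dg} gives $\osc_{B_{3R/4}}(u/M)\le cR$. Now \eqref{sup} follows from Theorem \ref{lip}. Equation \eqref{plap} is covered with $m=\max\{p,2\}$. For it, $\omega_{\R^n}(M,t)\le c(M)t^\gamma$ with some $\gamma>0$ by \cite{DB,To}, and Theorem \ref{trans} applies.
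\end{proof}

\section{Horizontal Calder\'on-Zygmund estimates}\label{scz}
\begin{proof}[Proof of Theorem \ref{cz}]
Let $R=1$, $\gamma=s/p$ and $f=(1+|\X u|)^p$, and assume that $F\in L^s(B_1)$. The normalization in the previous proof, with $\mu=1$, turns Theorem \ref{high} into the estimate
\begin{equation}\label{rev}
\left(\av_B(1+|\X w|)^{2s}\dx\right)^{1/(2\gamma)}\le c\av_{2B}(1+|\X w|)^p\dx
\end{equation}
for solutions $w$ of \eqref{eq} in a ball $2B$. Caccioppoli's inequality for \eqref{eqF}, the Sobolev-Poincar\'e inequality and Gehring's lemma in doubling spaces \cite{Za} give $p_0\in(p,s)$ such that
\begin{equation}\label{geh}
\left(\av_{2B}f^{p_0/p}\dx\right)^{p/p_0}\le c\av_{4B}f\dx+c\left(\av_{4B}|F|^{p_0}\dx\right)^{p/p_0}
\end{equation}
whenever $4B\subset B_1$. This standard argument uses only \eqref{growth}; compare \cite[Section 3.3]{MZZ}. Let $g^{p_0/p}$ be the non-centered maximal function of $|F|^{p_0}\chi_{B_1}$. Then $\int_{B_1}g^\gamma\le c\int_{B_1}|F|^s$, and the last term in \eqref{geh} is at most $c\inf_{4B}g$.

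\emph{Step 1: Comparison.} Let $w\in u+HW^{1,p}_0(2B)$ solve \eqref{eq} with flux $\tau$, and let $\D=\ip{\sigma-\tau}{\X u-\X w}$. By Lemma \ref{dir}, $\int_{2B}|\X w|^p\le c\int_{2B}f$. Testing with $u-w$ gives
\[
(b)_{2B}\int_{2B}\D\dx=\int_{2B}\ip{((b)_{2B}-b)\sigma+|F|^{p-2}F}{\X u-\X w}\dx .
\]
We use the inequalities of Young and H\"older, the boundedness of $b$, and \eqref{geh}. For every $\theta\in(0,1)$ they give
\[
\av_{2B}\D\dx\le\big(\theta+c(\theta)\eps^{1-p/p_0}\big)\av_{4B}f\dx+c(\theta)\av_{4B}g\dx .
\]
Choose $\eps$ so that $c(\theta)\eps^{1-p/p_0}\le\theta$, and let $h=f+c(\theta)g/\theta$. By \eqref{coarse} and \eqref{rev}, on $B$ we have $f\le f_1+f_2$ with $f_1=c\D$ and $f_2=c(1+|\X w|)^p$, where
\begin{equation}\label{split}
\av_Bf_1\dx\le c\theta\av_{4B}h\dx,\qquad\left(\av_Bf_2^{2\gamma}\dx\right)^{1/(2\gamma)}\le c\av_{4B}h\dx .
\end{equation}

\emph{Step 2: Exit times.} Let $\frac12\le\rho<r\le1$ and $\lambda>\lambda_0:=c(r-\rho)^{-Q}\int_{B_1}h$. For a.e. $x\in B_\rho\cap\{f>\lambda\}$ there is a radius $r_x<(r-\rho)/20$ such that the average of $h$ equals $\lambda$ on $B_{r_x}(x)$ and is at most $\lambda$ on $B_{20r_x}(x)$. Select disjoint balls $B^i$ of this kind such that the balls $5B^i$ cover these points. For $\Gamma\ge1$, \eqref{split} on $5B^i$ gives
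\[
\int_{5B^i\cap\{f>2\Gamma\lambda\}}f\le2\int_{5B^i}f_1+2\int_{5B^i\cap\{f_2>\Gamma\lambda\}}f_2\le c(\theta+\Gamma^{1-2\gamma})\lambda|B^i| .
\]
Since $\lambda|B^i|\le2\int_{B^i\cap\{h>\lambda/2\}}h$, summation yields
\[
\int_{B_\rho\cap\{f>2\Gamma\lambda\}}f\dx\le c(\theta+\Gamma^{1-2\gamma})\int_{B_r\cap\{h>\lambda/2\}}h\dx .
\]
Multiply by $\lambda^{\gamma-2}$ and integrate over $\lambda_0<\lambda<k/(2\Gamma)$. With $J(r)=\int_{B_r}f\min\{f,k\}^{\gamma-1}\dx<\infty$ we obtain
\[
J(\rho)\le c(\theta\Gamma^{\gamma-1}+\Gamma^{-\gamma})J(r)+c(\theta,\Gamma)\left(\int_{B_1}g^\gamma\dx+\lambda_0^{\gamma-1}\int_{B_1}f\dx\right).
\]
Choose first $\Gamma$ and then $\theta$ so that the coefficient of $J(r)$ is at most $1/2$. This fixes $\eps$. Apply the iteration lemma and let $k\to\infty$.
\end{proof}

\section{More equations: non-smooth functionals}\label{smore}
Multivalued maps were allowed in \eqref{eq} in order to cover convex integrands with corners.

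\begin{theorem}
Let $E\colon\R^n\to\R$ be convex, with $L^{-1}\Phi-L\le E\le L(\Phi+1)$ for some $\Phi$ as in \eqref{phi}. Let $u$ be a locally bounded local minimizer of $\int_\Omega E(\X u)\dx$. Then $\X u\in L^s_{\loc}(\Omega)$ for every $s<\infty$. If $\partial E$ satisfies \eqref{mon}, then $\X u\in L^\infty_{\loc}(\Omega)$, and Theorem \ref{trans} applies to $u$ with $A=\partial E$.
\end{theorem}
\begin{proof}
For $\sigma\in\partial E(\xi)$ we have $\ip\sigma\xi\ge E(\xi)-E(0)$ and $\ip\sigma\zeta\le E(\xi+\zeta)-E(\xi)$. So $\partial E$ satisfies \eqref{growth} with a larger constant. Let $B\Subset\Omega$ be a ball. The functional $\psi\mapsto\int_BE(\X u+\psi)\dx$ is convex and continuous on $L^q(B,\R^n)$. Its restriction to the subspace $\{\X\varphi:\varphi\in C_c^\infty(B)\}$ is minimal at $0$. By the Hahn-Banach theorem it has a subgradient $\sigma\in L^{q/(q-1)}(B,\R^n)$ at $0$ which annihilates this subspace. Localizing the subgradient inequality gives $\sigma\in\partial E(\X u)$ a.e. Hence $u$ solves \eqref{eq} in $B$, and Theorems \ref{lip}--\ref{high} apply.
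\end{proof}

\end{document}
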